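\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\renewcommand{\d}{\mathrm{d}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PD}{\operatorname{PD}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\Nf}{N^{\mathrm{free}}}

\title{On finite covers and the growth of periodic Reeb orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Colin, Dehornoy and Rechtman proved that non-degenerate Reeb flows on a closed $3$-manifold which is not a graph manifold have positive topological entropy. We remove the non-degeneracy assumption: on such a manifold, every Reeb flow of every contact structure has positive entropy and exponentially many periodic orbits. Moreover, the number of free homotopy classes containing a periodic orbit has a positive exponential growth rate, and our lower bounds are uniform over $C^0$-bounded sets of forms defining a given contact structure. Consequently, the closed $3$-manifolds carrying a Reeb flow with zero entropy are exactly the graph manifolds. The proof relies on a Seiberg--Witten estimate in finite covers which is linear in the degree.
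\end{abstract}

\maketitle

\section{Introduction and main results}

This paper deals with the constraints that the topology of a $3$-manifold puts on all of its Reeb flows. Manifolds and forms are smooth. A \emph{contact form} on a $3$-manifold $M$ is a $1$-form $\alpha$ for which $\alpha\wedge\d\alpha$ vanishes nowhere, and we use this volume form to orient $M$. The cooriented plane field $\xi=\ker(\alpha)$ is a \emph{contact structure}, with Euler class $e(\xi)$. The equations $\alpha(R_\alpha)=1$ and $\d\alpha(R_\alpha,\cdot)=0$ define the \emph{Reeb vector field}. The form is \emph{non-degenerate} when no periodic orbit, simple or not, has $1$ as an eigenvalue of its linearized return map.

We measure the complexity of the Reeb flow in three ways. Let $\htop(\alpha)$ be its topological entropy. Let $N_L(\alpha)$ be the number, possibly infinite, of simple periodic orbits of period at most $L$. Let $\Nf_L(\alpha)$ be the number of free homotopy classes represented by these orbits.

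We allow \emph{graph manifolds} to be reducible. By geometrization, a closed oriented $3$-manifold fails to be a graph manifold exactly when one of its prime summands has a hyperbolic piece in its JSJ decomposition. The piece may be the whole summand.

Colin and Honda \cite[Conjecture 2.10]{CH} predicted exponential growth for universally tight contact structures on hyperbolic manifolds. Vaugon \cite{Vaugon} considered manifolds with a non-trivial JSJ decomposition and a hyperbolic piece fibering over the circle. She found infinitely many contact structures on them for which $N_L(\alpha)$ grows exponentially whenever $\alpha$ is non-degenerate, assuming the foundations of contact homology if $\alpha$ has contractible orbits. Alves \cite{Alves1,Alves2} obtained positive entropy for all contact forms of several families of contact structures, including structures of this kind. Alves, Colin and Honda \cite{ACH} did the same for structures supported by sufficiently twisted pseudo-Anosov open books with connected binding. The strongest result we know for arbitrary contact structures is the following.

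\begin{theorem}[Colin--Dehornoy--Rechtman {\cite[Theorem 1.3]{CDR}}]\label{thm_CDR}
On a closed oriented $3$-manifold which is not a graph manifold, all Reeb vector fields in some $C^1$-neighborhood of the set of non-degenerate ones have positive topological entropy.
\end{theorem}

This settles the Colin--Honda conjecture in the form stated in \cite{Vaugon}. It gives no uniform lower bound for the entropy, so it does not pass to degenerate limits, and it says nothing about the homotopy classes of the orbits. Our main result addresses these three points.

\begin{theorem}\label{thm_main}
Let $M$ be a closed connected $3$-manifold which is not a graph manifold, and let $\alpha_0$ be any contact form on $M$. There exists $\kappa>0$ such that, for every smooth function $f:M\to(0,\infty)$, the form $\alpha=f\alpha_0$ satisfies
\[
\liminf_{L\to\infty}\frac{\log N_L(\alpha)}{L}\ \geq\ \htop(\alpha)\ \geq\ \limsup_{L\to\infty}\frac{\log \Nf_L(\alpha)}{L}\ \geq\ \frac{\kappa}{\max f}.
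\]
In particular, every Reeb flow on $M$ has positive topological entropy and its number of simple periodic orbits grows exponentially.
\end{theorem}

The first two inequalities are known general facts \cite{LS,Alves1}, and the new one is the third. We assume neither non-degeneracy, nor tightness, nor a fibration, and contact homology is not used. For comparison, Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu \cite{CGHHL} proved that possibly degenerate forms on these manifolds have infinitely many simple periodic orbits when $e(\xi)$ is torsion, and left the non-torsion case open.

The hypothesis on $M$ cannot be weakened. Indeed, every graph manifold carries a Bott-integrable Reeb flow by Geiges, Hedicke and Sa\u{g}lam \cite[Theorem 1.3]{GHS}, and such flows have zero entropy by Paternain \cite{Paternain}.

\begin{corollary}
A closed oriented connected $3$-manifold carries a Reeb flow with zero topological entropy if and only if it is a graph manifold.
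\end{corollary}

Theorem~\ref{thm_main} follows from two statements on finite covers. The first holds on every contact $3$-manifold. It produces periodic orbits of one contact structure from a filling of another. Here $\PD$ denotes Poincar\'e duality.

\begin{theorem}\label{thm_covers}
Let $\alpha_0$ be a contact form on a closed connected $3$-manifold $M$. There exists $K>0$ with the following property. Let $p:M'\to M$ be a connected cover of finite degree $d$, let $\alpha=f\,p^*\alpha_0$ with $0<f\leq1$, and let $\eta$ be a weakly fillable positive contact structure on $M'$. Then there is a finite, possibly empty, list of periodic orbits $\gamma_i$ of $R_\alpha$, with periods $T_i$, and a choice of signs such that
\[
2\sum_i\pm[\gamma_i]=\PD\big(e(\eta)-e(\ker\alpha)\big)\ \text{ in } H_1(M';\R)
\qquad\text{and}\qquad \sum_iT_i\leq Kd.
\]
\end{theorem}

The second statement provides many such $\eta$. Let $B$ be the wedge of two circles.

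\begin{theorem}\label{thm_euler}
Let $M$ be a closed oriented connected $3$-manifold which is not a graph manifold. There exist a connected finite cover $M_0$ of $M$, a $\pi_1$-surjective map $\psi:M_0\to B$ and $c>0$ with the following property. Let $B'\to B$ be a connected cover of finite degree $d$ and let $\psi':M'\to B'$ be the pull-back of $\psi$. As $\eta$ ranges over the weakly fillable positive contact structures on $M'$, the class $\psi'_*\PD(e(\eta))\in H_1(B';\R)$ takes at least $\frac12\exp(cd)$ values.
\end{theorem}

Thus exponentially many classes in $H_1(B';\R)$ come from collections of orbits with total period $O(d)$. If $B'$ has no short cycles, then short orbits contribute nothing, and there must be exponentially many long ones.

Several ideas are borrowed. Chen \cite{Chen} used the Seiberg--Witten invariants of closed symplectic manifolds to find periodic Reeb orbits. Large perturbations of the equations by a $2$-form, possibly a vanishing one, are due to Taubes \cite{Taubes94,Taubes99}. Gay and Kirby \cite{GK} obtained caps with overtwisted boundary by adding a trivial handle to a surface, and Lemma~\ref{lemma_cap} is a variant of their construction. The passage from taut foliations to closed symplectic manifolds is the one used by Kronheimer and Mrowka \cite{KM04}. Lemma~\ref{lemma_norm} is in the spirit of the norm comparisons of \cite{BSV,BD}.

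Our method leaves two questions open.

\begin{question}
Can the upper limit in Theorem~\ref{thm_main} be replaced by a lower limit?
\end{question}

\begin{question}
For hypertight contact structures, does cylindrical contact homology detect exponentially many of the homotopy classes found here?
\end{question}

Sections~\ref{sec_fillings} and~\ref{sec_SW} state the results we need on fillings and on the Seiberg--Witten equations. In Section~\ref{sec_model} we build a symplectic manifold which determines the constant $K$. Theorem~\ref{thm_covers} is proved in Section~\ref{sec_covers}, Theorem~\ref{thm_euler} in Section~\ref{sec_euler} and Theorem~\ref{thm_main} in Section~\ref{sec_growth}.

\section{Fillings and cobordisms}\label{sec_fillings}

A general reference for this section is \cite{Geiges}. For a compact oriented surface $\Sigma$, let $\chi_-(\Sigma)$ be the sum of $\max(0,-\chi)$ over its components. The \emph{Thurston norm} $x(\sigma)$ of a class $\sigma\in H_2(Y;\Z)$ of a closed oriented $3$-manifold $Y$ is the least value of $\chi_-$ on embedded representatives.

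\subsection{Weak fillings}
A \emph{weak filling} of a positive contact structure $\eta$ on $Y$ is a compact symplectic manifold $(F,\omega_F)$ with oriented boundary $Y$ and $\omega_F|_\eta>0$. In that case $c_1(F)|_Y=e(\eta)$. Replacing $\omega_F$ by $-\omega_F$ gives a weak filling of $\eta$ with the opposite coorientation.

\begin{fact}\label{fact_fill}\leavevmode
\begin{enumerate}
\item A weakly fillable structure $\eta$ is tight. Hence $|\langle e(\eta),\Sigma\rangle|\leq\chi_-(\Sigma)$ for every closed oriented embedded surface $\Sigma$ \cite{El92}.
\item Joining two weak fillings by a Weinstein $1$-handle gives a weak filling of the contact connected sum. The manifolds $S^3$ and $S^1\times S^2$ carry weakly fillable structures.
\item Every weak filling embeds symplectically in a closed symplectic $4$-manifold \cite{El04,Etnyre}.
\end{enumerate}
\end{fact}

\begin{theorem}[Gabai, Eliashberg--Thurston]\label{thm_gabai}
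Let $Y$ be closed, oriented, connected and irreducible, and let $\sigma\in H_2(Y;\Z)$ be non-zero. There is a weakly fillable positive contact structure $\eta$ on $Y$ with $\langle e(\eta),\sigma\rangle=x(\sigma)$.
\end{theorem}

Indeed, a norm-minimizing surface is a union of leaves of a taut foliation \cite[Theorem 5.5]{Gabai}. This foliation is $C^0$-approximated by weakly semi-fillable positive contact structures, by \cite{ET} if it is smooth and by \cite{Bowden,KR} in general. The other boundary component of the semi-filling can be capped \cite{El04,Etnyre}. Finally, one chooses the coorientation to get the right sign.

\subsection{Liouville cobordisms}
A \emph{Liouville cobordism} is a compact manifold $W$ with a $1$-form $\lambda$ such that $\d\lambda$ is symplectic and the vector field dual to $\lambda$ is transverse to $\partial W$. This field points inward along the \emph{concave} boundary $\partial_-W$ and outward along the \emph{convex} boundary $\partial_+W$.

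\begin{theorem}[Eliashberg--Murphy {\cite[Theorem 1.1]{EM}}]\label{thm_EM}
Let $W$ be a connected $4$-dimensional cobordism between non-empty, possibly disconnected, contact manifolds $(\partial_\pm W,\xi_\pm)$. Assume that the symplectization forms on collars of $\partial_\pm W$ extend to a non-degenerate $2$-form on $W$. Assume also that each of $\xi_-$ and $\xi_+$ is overtwisted on at least one component. Then $W$ has a structure of Liouville cobordism with concave boundary $(\partial_-W,\xi_-)$ and convex boundary $(\partial_+W,\xi_+)$.
\end{theorem}

\section{Seiberg--Witten equations}\label{sec_SW}

\subsection{The perturbed equations}
We follow the conventions of \cite{KM07}. Consider an oriented Riemannian $4$-manifold with a $\mathrm{Spin}^c$ structure, positive spinor bundle $S^+$ and Clifford multiplication $\mathrm{cl}$. For $\Phi\in S^+$, define a real self-dual $2$-form $q(\Phi)$ by
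\[
\langle q(\Phi),\beta\rangle=\langle \mathrm{cl}(i\beta)\Phi,\Phi\rangle\quad\text{for all real self-dual }\beta .
\]
The eigenvalues of $\mathrm{cl}(i\beta)$ are $\pm\sqrt2|\beta|$, so $|q(\Phi)|=\sqrt2|\Phi|^2$.

For a $\mathrm{Spin}^c$ connection $A$, let $\Theta_A$ be $i$ times the curvature of $\det S^+$. It is a real closed $2$-form representing $2\pi c_1(S^+)$. If $D_A\Phi=0$, the Weitzenb\"ock formula gives
\begin{equation}\label{eq_weitz}
\operatorname{Re}\langle\nabla_A^*\nabla_A\Phi,\Phi\rangle+\tfrac14\scal\,|\Phi|^2=\tfrac12\langle\Theta_A^+,q(\Phi)\rangle .
\end{equation}

\begin{theorem}[Taubes \cite{Taubes94}]\label{thm_taubes}
Let $X$ be a closed connected symplectic $4$-manifold with $b^+(X)\geq2$. Its canonical $\mathrm{Spin}^c$ structure has Seiberg--Witten invariant $\pm1$. Hence, for this $\mathrm{Spin}^c$ structure, for every metric, every real $2$-form $\beta$ and every $r>0$, there is a solution of
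\begin{equation}\label{eq_SW}
D_A\Phi=0,\qquad \Theta_A^+=r\big(\beta^+-q(\Phi)\big).
\end{equation}
\end{theorem}

These are the usual perturbed equations with a rescaled spinor. We will use metrics and forms $\beta$ that are unrelated to the symplectic form of $X$.

\subsection{The canonical spinor}
Let $\omega$ be a symplectic form on a $4$-manifold, $J$ a compatible almost complex structure and $g=\omega(\cdot,J\cdot)$. Then $\omega$ is self-dual and $|\omega|=\sqrt2$. The spinor bundle $S_J^+$ determined by $J$ has a unit section $u$ with $q(u)=\omega$. There is a unique $\mathrm{Spin}^c$ connection for which $\nabla u$ is orthogonal to $u$, and $u$ is harmonic for this connection \cite{Taubes94}. Write $\Theta_J$ for its curvature form. As $|u|=1$, equation~\eqref{eq_weitz} becomes
\begin{equation}\label{eq_canonical}
\big(|\nabla u|^2+\tfrac14\scal\big)\,\mathrm{vol}_g=\tfrac12\,\Theta_J\wedge\omega .
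\end{equation}

\subsection{Energy and cycles}
For a section $a$ of a Hermitian line bundle $E$, a unitary connection $\nabla$ and $r>0$, set
\[
\mathcal E_r(a,\nabla)=\int\Big(|\nabla a|^2+\frac1r|F_\nabla|^2+\frac r4\big(1-|a|^2\big)^2\Big).
\]

\begin{theorem}[Parise--Pigati--Stern {\cite[Theorem 1.2(i)]{PPS}}]\label{thm_PPS}
Let $E$ be a Hermitian line bundle over a closed oriented Riemannian $3$-manifold. Assume that $r_k\to\infty$ and that smooth pairs $(a_k,\nabla_k)$ satisfy $\liminf\mathcal E_{r_k}(a_k,\nabla_k)\leq C$. Then there is an integral $1$-cycle, in the sense of currents, which is Poincar\'e dual to $c_1(E)$ and has mass at most $C/2\pi$.
\end{theorem}

The statement in \cite{PPS} assumes $|a_k|\leq1$. To reduce to it, replace $a_k$ by $a_k/\max(1,|a_k|)$, which does not increase the energy, and approximate in $W^{1,2}$ by smooth sections of norm at most $1$.

\section{A symplectic manifold with concave ends}\label{sec_model}

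Let $Q$ be the Stein domain obtained by attaching a $2$-handle to the $4$-ball along a Legendrian $(2,5)$ torus knot with Thurston--Bennequin number $3$ and rotation number $0$ (see \cite{Gompf}). It is simply connected, $c_1(Q)=0$, and $H_2(Q;\Z)$ is generated by a class of square $2$. In this section we only use $Q$ as a smooth oriented manifold.

\subsection{A cap with overtwisted boundary}

\begin{lemma}\label{lemma_cap}
There are a compact connected codimension $0$ submanifold $C\subset\operatorname{int}Q$ and a closed surface $D\subset\operatorname{int}C$ such that
\begin{enumerate}
\item the restriction $H^2(Q;\Z)\to H^2(C;\Z)$ is an isomorphism,
\item $C$ has a symplectic form inducing its orientation, with a primitive on $C\setminus D$ for which $\partial C$ is concave and overtwisted.
\end{enumerate}
\end{lemma}

\begin{proof}
Represent a generator of $H_2(Q;\Z)$ by a connected embedded surface. Take a chart in which it is $\R^2\subset\R^3\subset\R^4$ and add a trivial handle to it inside $\R^3$. Call the result $D$. The handle has a compressing disk $\Delta\subset\R^3$ whose boundary does not separate $D$.

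Let $\nu$ be a thin closed tubular neighborhood of $D$, and let $\rho:\nu\to[0,\frac12]$ be a multiple of the squared norm in the fibers. As $D\cdot D>0$, the circle bundle $\partial\nu$ has a connection form $\theta$ with $\d\theta=-\sigma$, where $\sigma$ is a positive area form on $D$. The knot $\Lambda=\Delta\cap\partial\nu$ is a section over $\partial\Delta$. Since $\partial\Delta$ is non-separating, every $1$-form on it extends to a closed $1$-form on $D$. Subtracting such a form from $\theta$, we may assume that $\theta$ vanishes along $\Lambda$.

The form
\[
\d\big((\rho-1)\theta\big)=\d\rho\wedge\theta+(1-\rho)\sigma
\]
extends across $D$ as a symplectic form on $\nu$. Its Liouville field $(\rho-1)\partial_\rho$ points inward, so $(\partial\nu,\ker\theta)$ is concave. The knot $\Lambda$ is Legendrian, and its contact framing is given by the direction of the circle fibers. Along $\Lambda$ this is the fourth coordinate direction, which extends to a normal field of $\Delta$. Thus the union $C$ of $\nu$ and a neighborhood of $\Delta$ is obtained from $\nu$ by attaching a smooth $2$-handle along $\Lambda$ with its contact framing.

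Let $\Lambda'$ be a Legendrian stabilization of $\Lambda$, performed inside a standard neighborhood of $\Lambda$. The framing of the handle is the contact framing of $\Lambda'$ plus one. Contact $(+1)$-surgery is undone by a Legendrian surgery \cite[Proposition 6.4.5]{Geiges}. So the trace of the contact $(+1)$-surgery on $\Lambda'$, read backwards, is a Weinstein cobordism with convex boundary $(\partial\nu,\ker\theta)$. Rescale it and glue it to $\nu$ along a piece of symplectization. This extends the symplectic form and its primitive to $C$, with concave boundary.

A contact push-off of $\Lambda$ lying outside the standard neighborhood survives the surgery. It now bounds a meridian disk, and the disk framing equals its contact framing. Hence $\partial C$ is overtwisted.

Finally, $C$ retracts onto $D\cup\Delta$. So $H_1(C;\Z)$ is free and $H_2(C;\Z)$ is generated by $[D]$, which gives (1).
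\end{proof}

\subsection{Prescribing one end}
Let $(M,\alpha_0)$ be as in Theorem~\ref{thm_covers}. Let
\[
V=\big([0,1]\times M\big)\,\natural\,Q
\]
be the boundary connected sum, performed along $\{1\}\times M$. Let $\widehat V$ be obtained from $V$ by attaching an open collar to $\partial V$.

\begin{proposition}\label{prop_model}
There are a symplectic form $\omega$ on $\widehat V$, inducing its orientation, and a primitive $\lambda$ of $\omega$ on $\widehat V\setminus D$ such that
\begin{enumerate}
\item the collar is $\big((0,1]\times\partial V,\ \lambda=\tau\beta_0\big)$, where $\beta_0$ is a contact form and the coordinate $\tau$ tends to $0$ at infinity,
\item the end corresponding to $\{0\}\times M$ has a neighborhood $\big((0,3)\times M,\ \lambda=t\alpha_0\big)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $W=V\setminus\operatorname{int}C$. It is connected, and its boundary consists of $\{0\}\times M$, of $\partial C$ and of a third component $Y_1$. Let $V_0$ be the disjoint union of $C$ and a collar of $\{0\}\times M$. Give the collar the symplectization form of $\alpha_0$, with $\{0\}\times M$ concave. Choose a compatible almost complex structure on $V_0$ and extend the associated metric to $V$.

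By Lemma~\ref{lemma_cap}, the map $H^2(V;\Z)\to H^2(V_0;\Z)$ is onto. So the $\mathrm{Spin}^c$ structure of $V_0$ extends to $V$. The only obstruction to extending the unit spinor $u$ lies in
\[
H^4(V,V_0;\pi_3(S^3))\cong H_0(W,Y_1;\Z)=0 .
\]
The extended spinor defines a non-degenerate form $q(u)$ and an almost complex structure on $V$. The complex tangencies to $Y_1$ are homotopic to an overtwisted contact structure having the sign required of a concave boundary \cite{El89}. Deform the almost complex structure and the $2$-form near $Y_1$ accordingly.

Theorem~\ref{thm_EM} now applies to $W$, with $\partial_+W=\partial C$ and $\partial_-W=(\{0\}\times M)\sqcup Y_1$. Multiply the resulting Liouville form by a small constant and glue $W$ to $C$ along a piece of symplectization. Then attach the negative half of the symplectization of $\partial V$. This gives (1). We get (2) after multiplying $\lambda$ by a large constant.
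\end{proof}

Fix a compatible almost complex structure $J_0$ on $\widehat V$ which is invariant on the collar under the dilations of $\tau$. The associated metric is homogeneous of degree one under these dilations. On the collar, $\scal$ and $|\nabla u|^2$ are therefore $O(1/\tau)$, and the volume form is $\tau\,\d\tau\wedge\beta_0\wedge\d\beta_0$. So each term of \eqref{eq_canonical} is integrable, and we set
\begin{equation}\label{eq_K}
K=\max\Big(1,\ -\frac12\int_{\widehat V}\Theta_{J_0}\wedge\omega\Big).
\end{equation}

\section{Periodic orbits in finite covers}\label{sec_covers}

We now prove Theorem~\ref{thm_covers} with the constant \eqref{eq_K}. We first embed a cover of $V$ smoothly in a closed symplectic manifold built from a filling of $\eta$. We then perturb the Seiberg--Witten equations by the lift of $\omega$ and shrink the rest of the closed manifold. The resulting energy bound does not depend on the filling. It is also unaffected when we stretch the metric in a way that penalizes all directions but that of $R_\alpha$, and this produces the orbits.

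Fix $M'$, $d$, $\alpha$ and $\eta$ as in the theorem, and write $\xi'=\ker\alpha$. As $\pi_1(V)=\pi_1(M)$, the cover $M'$ determines covers $V'$ of $V$ and $\widehat V'$ of $\widehat V$. The manifold $V'$ is the boundary connected sum of $[0,1]\times M'$ with $d$ copies of $Q$. We keep the notation $\omega$, $\lambda$, $J_0$ for the lifts, and we let $D'$ be the preimage of $D$.

\subsection{The closed manifold}

\begin{lemma}\label{lemma_X}
There is an orientation-preserving smooth embedding of $V'$ in a closed connected symplectic manifold $X$ such that $b^+(X)\geq2$, the class $c_1(X)$ restricts to $e(\eta)$ on $\{0\}\times M'$, and $c_1(X)$ vanishes on every component of $D'$.
\end{lemma}

\begin{proof}
Join a connected weak filling $F$ of $\eta$ to $d+1$ copies of the Stein domain $Q$ by Weinstein $1$-handles, and embed the result in a closed manifold $X$ by Fact~\ref{fact_fill}. The union of a collar of $\partial F$ with $d$ of these copies and their $1$-handles is diffeomorphic to $V'$. We have $b^+(X)\geq d+1$, $c_1(F)|_{M'}=e(\eta)$ and $c_1(Q)=0$.
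\end{proof}

Restrict the canonical $\mathrm{Spin}^c$ structure of $X$ to $V'$ and extend it over the collar to $\widehat V'$. For any $\omega$-compatible $J$, its spinor bundle is $S_J^+\otimes E$ for some Hermitian line bundle $E$. On $M'$ we have
\begin{equation}\label{eq_E}
2c_1(E)=e(\eta)-e(\xi').
\end{equation}

\subsection{The energy estimate}

\begin{proposition}\label{prop_energy}
Let $J$ be an $\omega$-compatible almost complex structure on $\widehat V'$ equal to $J_0$ outside a compact set, and let $U\subset\widehat V'$ be a compact domain. For all large $r$, there are a section $a_r$ and a unitary connection $\nabla_r$ of $E|_U$ such that, for the metric $g=\omega(\cdot,J\cdot)$ on $U$,
\[
\limsup_{r\to\infty}\mathcal E_r(a_r,\nabla_r)\leq 2Kd .
\]
\end{proposition}

\begin{proof}
Constants implicit in $O(\cdot)$ and $o(\cdot)$ may depend on everything except $r$. We write $\|\cdot\|$ for $L^2$ norms.

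\emph{Step 1: a topological integral.} The structures $J$ and $J_0$ are homotopic relative to the complement of a compact set. So $\Theta_J-\Theta_{J_0}$ is the differential of a compactly supported $1$-form. By \eqref{eq_canonical} and Stokes' theorem,
\begin{equation}\label{eq_top}
-\int_{\widehat V'}\big(|\nabla u|^2+\tfrac14\scal\big)=-\frac12\int_{\widehat V'}\Theta_{J_0}\wedge\omega\leq Kd .
\end{equation}

\emph{Step 2: metrics and forms on $X$.} After adding part of the collar to $V'$ and rescaling $\tau$, we may assume that $J=J_0$ outside $V'$. Let $X_{\mathrm{out}}=X\setminus\operatorname{int}V'$. Identify a collar of its boundary with $(\frac12,1]\times\partial V'\subset\widehat V'$. Extend $g$ and $\lambda$ from this collar to a metric $g_{\mathrm{out}}$ and a $1$-form $\lambda_{\mathrm{out}}$ on $X_{\mathrm{out}}$, in an arbitrary way.

For $r\geq2$, let $V_r=V'\cup([\frac1r,1]\times\partial V')$. By homogeneity,
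\[
(V_r,\ g,\ \omega)\qquad\text{and}\qquad\big(X_{\mathrm{out}},\ \tfrac1r g_{\mathrm{out}},\ \tfrac1r\d\lambda_{\mathrm{out}}\big)
\]
glue smoothly. The result is a copy of $X$ with a metric $g_r$ and a closed $2$-form $\omega_r$. This form is exact outside $D'$, so its class is a combination of the duals of the components of $D'$. By Lemma~\ref{lemma_X},
\begin{equation}\label{eq_zero}
c_1(X)\cdot[\omega_r]=0 .
\end{equation}

On $V_r$ the form $\omega_r$ is self-dual of norm $\sqrt2$. The piece $X_{\mathrm{out}}$ has volume $O(r^{-2})$, and there $|\omega_r|=O(1)$ and $\scal=O(r)$. Together with the behavior on the collar, this gives
\begin{equation}\label{eq_small}
\|\omega_r^-\|=O(1/r),\qquad \|\scal\|^2=O(\log r),\qquad
\int_X\scal\,\frac{|\omega_r^+|}{\sqrt2}=\int_{\widehat V'}\scal+o(1).
\end{equation}

\emph{Step 3: a global identity.} By Theorem~\ref{thm_taubes}, there is a solution $(A,\Phi)$ of \eqref{eq_SW} for the metric $g_r$ and $\beta=\omega_r$. Write $\Theta=\Theta_A$. Substitute $q(\Phi)=\omega_r^+-\Theta^+/r$ in \eqref{eq_weitz} and integrate over $X$:
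\begin{equation}\label{eq_identity}
\|\nabla_A\Phi\|^2+\frac{\|\Theta^+\|^2}{2r}=-\frac14\int_X\scal\,|\Phi|^2+\frac12\int_X\langle\Theta^+,\omega_r^+\rangle .
\end{equation}
We have
\begin{equation}\label{eq_CW}
\|\Theta^-\|^2=\|\Theta^+\|^2-4\pi^2c_1(X)^2 .
\end{equation}
By \eqref{eq_zero}, the last integral in \eqref{eq_identity} equals $\int_X\langle\Theta^-,\omega_r^-\rangle$. It is therefore $O\big((1+\|\Theta^+\|)/r\big)$. Taking norms in the curvature equation gives
\begin{equation}\label{eq_norm}
\Big|\,|\Phi|^2-\frac{|\omega_r^+|}{\sqrt2}\Big|\leq\frac{|\Theta^+|}{\sqrt2\,r}.
\end{equation}
By \eqref{eq_small} and the Cauchy--Schwarz inequality, the right-hand side of \eqref{eq_identity} is thus
\[
-\frac14\int_{\widehat V'}\scal+o(1)+O\Big(\sqrt{\tfrac{\log r}{r}}\Big)\frac{\|\Theta^+\|}{\sqrt r}.
\]
The left-hand side is at least $\frac12(\|\Theta^+\|/\sqrt r)^2$. Hence $\|\Theta^+\|=O(\sqrt r)$, and
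\begin{equation}\label{eq_global}
\|\nabla_A\Phi\|^2+\frac{\|\Theta^+\|^2}{2r}=-\frac14\int_{\widehat V'}\scal+o(1).
\end{equation}

\emph{Step 4: removing the canonical spinor.} Let $\zeta:\widehat V'\to[0,1]$ be smooth, compactly supported and equal to $1$ on $U$. For large $r$ its support lies in $V_r$. There, $A$ is the product of the canonical connection with a unitary connection $\nabla_r$ on $E$. Write $\Phi=u\otimes a+b$, where $a$ is a section of $E$ and $b$ is a section of $u^\perp\otimes E$.

We have $\langle q(\Phi),\omega\rangle=2(|a|^2-|b|^2)$, so the curvature equation gives $\big||a|^2-|b|^2-1\big|\leq|\Theta^+|/(\sqrt2\,r)$. With \eqref{eq_norm}, this yields
\begin{equation}\label{eq_ab}
\big|1-|a|^2\big|\leq\frac{|\Theta^+|}{\sqrt2\,r},\qquad |b|^2\leq\frac{|\Theta^+|}{\sqrt2\,r}.
\end{equation}
In particular, $|a|^2\to1$ and $b\to0$ in $L^2$ on the support of $\zeta$.

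The component of $\nabla_A\Phi$ along $u$ is $\nabla_ra+O(|b|)$. By \eqref{eq_global}, $\nabla_ra$ is therefore bounded in $L^2$ on the support of $\zeta$. The other component is $\nabla u\otimes a+\nabla^\perp b$, where $\nabla^\perp$ is the projected connection on $u^\perp\otimes E$. Thus
\[
|\nabla_A\Phi|^2\geq|\nabla_ra|^2+|a|^2|\nabla u|^2-O\big(|b|\,|\nabla_ra|\big)+2\operatorname{Re}\langle\nabla^\perp b,\nabla u\otimes a\rangle .
\]
Multiply by $\zeta$ and integrate. After an integration by parts in the last term, the last two terms are bounded by a constant times $\int_{\operatorname{supp}\zeta}|b|(|a|+|\nabla_ra|)$, which tends to $0$. Hence
\[
\|\nabla_A\Phi\|^2\geq\int_U|\nabla_ra|^2+\int\zeta|\nabla u|^2-o(1).
\]
Insert this in \eqref{eq_global} and take the upper limit in $r$. Then let $\zeta$ increase to $1$ and use \eqref{eq_top}. We get
\begin{equation}\label{eq_final}
\limsup_{r\to\infty}\Big(\int_U|\nabla_ra|^2+\frac{\|\Theta^+\|^2}{2r}\Big)\leq Kd .
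\end{equation}

It remains to bound the two other terms of $\mathcal E_r$. Since $2iF_{\nabla_r}=\Theta-\Theta_J$, equations \eqref{eq_CW} and \eqref{eq_ab} give
\[
\frac1r\int_U|F_{\nabla_r}|^2\leq\frac{\|\Theta^+\|^2}{2r}+o(1),\qquad
\frac r4\int_U\big(1-|a|^2\big)^2\leq\frac{\|\Theta^+\|^2}{8r}.
\]
With $a_r=a$, the proposition follows from \eqref{eq_final}.
\end{proof}

\subsection{From cycles to periodic orbits}

\begin{proof}[Proof of Theorem~\ref{thm_covers}]
Since $0<f\leq1$, the map $(t,y)\mapsto(tf(y),y)$ embeds $U=[1,2]\times M'$ in the region $(0,3)\times M'$ of $\widehat V'$. It pulls $\lambda$ back to $t\alpha$. Fix a $\d\alpha$-compatible complex structure on $\xi'$. Let $g_\xi$ be the associated metric on $\xi'$, extended by zero in the direction of $R_\alpha$.

For each integer $n\geq1$, define $J_n$ on $U$ by this complex structure on $\xi'$ and by $J_n\partial_t=nR_\alpha$. Extend it to an $\omega$-compatible structure equal to $J_0$ outside a compact set. On $U$ the associated metric is
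\[
n\,\d t^2+h_{n,t},\qquad\text{where}\quad h_{n,t}=\tfrac1n\alpha^2+t\,g_\xi .
\]

Fix $n$ and apply Proposition~\ref{prop_energy} to $J_n$. Restriction to a slice $\{t\}\times M'$ does not increase the energy density, and the volume form of $U$ is $\sqrt n\,\d t\wedge\mathrm{vol}_{h_{n,t}}$. By Fatou's lemma along a sequence $r\to\infty$, there is $t\in[1,2]$ for which the lower limit of the energies on $(\{t\}\times M',h_{n,t})$ is at most $2Kd/\sqrt n$. Theorem~\ref{thm_PPS} gives an integral cycle $Z_n$ in $M'$, dual to $c_1(E)$, with $h_{n,t}$-mass at most $Kd/\sqrt n$. Put $G_n=\alpha^2+n\,g_\xi$. As $G_n\leq n\,h_{n,t}$, the $G_n$-mass of $Z_n$ is at most $Kd$.

The metrics $G_n$ increase with $n$. By the Federer--Fleming compactness theorem \cite[4.2.17]{Federer}, a subsequence of $(Z_n)$ converges to an integral cycle $Z$. By \eqref{eq_E},
\[
2[Z]=\PD\big(e(\eta)-e(\xi')\big)\quad\text{in }H_1(M';\R).
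\]
Mass is lower semicontinuous, so the $G_n$-mass of $Z$ is at most $Kd$ for every $n$. Therefore $Z$ is almost everywhere tangent to $\pm R_\alpha$.

By \cite[4.2.25]{Federer}, $Z$ is a countable sum of simple closed Lipschitz curves whose $G_1$-lengths add up to its $G_1$-mass. Each of them is almost everywhere tangent to $\pm R_\alpha$, so its transverse coordinates in a flow box are locally constant. It is thus a periodic orbit, traversed forwards or backwards, and its $G_1$-length is its period. Periods are bounded below, so the sum is finite.
\end{proof}

\section{Hyperbolicity and Euler classes}\label{sec_euler}

This section proves Theorem~\ref{thm_euler}. We construct a map $\psi$ which is constant outside a hyperbolic piece. Hyperbolic geometry shows that most signed sums of the surfaces dual to the edges of $B'$ have Thurston norm of order $d$. A single Euler class can detect the norm of only an exponentially small proportion of them.

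\subsection{Construction of the cover}
A group is \emph{large} if some subgroup of finite index maps onto the free group $F_2=\pi_1(B)$. We use the following results.

\begin{fact}\label{fact_groups}\leavevmode
\begin{enumerate}
\item The fundamental group of an oriented hyperbolic $3$-manifold of finite volume is large (\cite{Agol} in the closed case and \cite{CLR} otherwise).
\item If $G$ is finitely generated and large and $g_1,\dots,g_k\in G$, then the quotient $G/\langle\!\langle g_1^n,\dots,g_k^n\rangle\!\rangle$ is large for infinitely many $n\geq1$ \cite{Lackenby}.
\item Let $H$ be a JSJ piece of a closed oriented irreducible $3$-manifold $P$. Every finite index subgroup of $\pi_1(H)$ contains the intersection of $\pi_1(H)$ with a finite index normal subgroup of $\pi_1(P)$ \cite[Theorem A]{WZ}.
\item A closed oriented irreducible $3$-manifold has a finite regular cover which is either $S^3$ or irreducible with $b_1>0$ (by geometrization and \cite{Agol}, see \cite{AFW}).
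\end{enumerate}
\end{fact}

\begin{lemma}\label{lemma_M0}
If $M$ is not a graph manifold, it has a connected finite cover $M_0=P_0\# Y$ such that
\begin{enumerate}
\item $Y$ carries a weakly fillable positive contact structure,
\item $P_0$ is irreducible and contains a compact connected submanifold $H_0$, bounded by a possibly empty union of incompressible tori, whose interior is hyperbolic of finite volume,
\item there is a map $\psi:P_0\to B$ with $\psi_*\pi_1(H_0)=F_2$ which sends the complement of $H_0$, and the ball used in the connected sum, to the vertex.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H$ be a hyperbolic piece of a prime summand $P$ of $M$. Apply items (1) and (2) of Fact~\ref{fact_groups} to $\pi_1(H)$ and to generators of its peripheral subgroups. We get a large quotient in which all peripheral subgroups have finite image. Since $F_2$ is torsion-free, a finite index subgroup $G_1\subset\pi_1(H)$ has a surjection onto $F_2$ which kills all the peripheral elements of $G_1$.

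By item (3), there are a finite regular cover $P_0$ of $P$ and a component $H_0$ of the preimage of $H$ with $\pi_1(H_0)\subset G_1$. The image of $\pi_1(H_0)$ has finite index in $F_2$, so it maps in turn onto $F_2$. Realize the resulting surjection by a map $H_0\to B$. This map is null-homotopic on each boundary torus. Make it equal to the vertex near $\partial H_0$ and on a ball, and extend it by a constant to $P_0$. In particular, $b_1(P_0)>0$.

For each of the other irreducible summands of $M$, choose a cover as in item (4). Let $M_0$ correspond to the kernel of the map from $\pi_1(M)$ to the product of all the deck groups. Then $M_0$ is a connected sum of copies of the chosen covers, including $P_0$, and of copies of $S^1\times S^2$. Each of these carries a weakly fillable positive structure by Theorem~\ref{thm_gabai} or Fact~\ref{fact_fill}, and so does any connected sum of them.
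\end{proof}

We extend $\psi$ to $M_0$ by a constant. We may assume that it is transverse to the midpoints of the two edges of $B$, with preimages $\Sigma^1$ and $\Sigma^2$.

Let $B'\to B$ be a connected cover of degree $d$. It has $d$ vertices and a set $I$ of $2d$ oriented edges. The induced covers $H'$, $P'$, $M'$ of $H_0$, $P_0$, $M_0$ are connected. The manifold $P'$ is irreducible, and $M'$ is the connected sum of $P'$ with $d$ copies of $Y$. The preimage of the midpoint of an edge $j\in I$ is a closed oriented surface $\Sigma_j$, diffeomorphic to $\Sigma^1$ or $\Sigma^2$. We view it in both $P'$ and $M'$.

For a $1$-cochain $\epsilon\in\Z^I$, set
\[
\sigma_\epsilon=\sum_{j\in I}\epsilon_j[\Sigma_j]\in H_2(P';\Z),\qquad
\|\epsilon\|=\min_w|\epsilon-\delta w|_1 ,
\]
where $w$ ranges over the real $0$-cochains of $B'$. The class $\sigma_\epsilon$ is dual to $\psi'^*[\epsilon]$. By linear duality,
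\begin{equation}\label{eq_dual}
\|\epsilon\|=\max\{\langle\epsilon,z\rangle : z\in\R^I\text{ is a cycle and }|z|_\infty\leq1\}.
\end{equation}

\subsection{A lower bound for the Thurston norm}

\begin{lemma}\label{lemma_norm}
There is $C_1>0$, independent of $B'$, such that $\|\epsilon\|\leq C_1\,x(\sigma_\epsilon)$ for all $\epsilon\in\Z^I$.
\end{lemma}

\begin{proof}
Identify $H_0$ with the complement of disjoint horoball cusp neighborhoods in a complete hyperbolic manifold. Let $z$ be a cycle in $B'$ with $|z|_\infty\leq1$. We first represent $z$ by a bounded closed $2$-form on $H'$.

Let $\widetilde H$ be the universal cover of $\operatorname{int}H_0$, let $\Gamma=\pi_1(H_0)$ and let $\Gamma'=\pi_1(H')$. Choose $g_1,g_2\in\Gamma$ mapping to the two generators of $F_2$. Choose a compactly supported $3$-form $\mu$ on $\widetilde H$ with integral $1$, and compactly supported $2$-forms $\Omega^1,\Omega^2$ with $\d\Omega^i=\mu-(g_i)_*\mu$. The function $\sum_{g\in\Gamma}(|g_*\Omega^1|+|g_*\Omega^2|)$ is bounded by a constant $C_0$ which does not depend on $B'$.

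The vertices of $B'$ are the cosets $\Gamma'g$, and each edge $j$ goes from some $\Gamma'g$ to $\Gamma'gg_i$. Let $\Omega_j$ be the push-forward of $g_*\Omega^i$ to $H'$. The form $\Omega=\sum_jz_j\Omega_j$ is supported in $\operatorname{int}H'$ and satisfies $|\Omega|\leq C_0$. It is closed because $z$ is a cycle.

Let $\beta$ be a closed $1$-form representing $\psi'^*[\epsilon]$, let $\varphi$ be a primitive of its lift to $\widetilde H$, and set $m(g)=\int\varphi\,g_*\mu$. By Stokes' theorem,
\[
\int_{H'}\beta\wedge\Omega_j=m(gg_i)-m(g).
\]
For $h\in\Gamma'$, the difference $m(hg)-m(g)$ is the period of $\beta$ on $h$. So the cochains $j\mapsto\int\beta\wedge\Omega_j$ and $\epsilon$ have the same sum along every closed edge path. Therefore, for any surface $\Sigma$ representing $\sigma_\epsilon$,
\begin{equation}\label{eq_pairing}
\langle\epsilon,z\rangle=\int_{H'}\beta\wedge\Omega=\int_\Sigma\Omega .
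\end{equation}

Take $\Sigma$ norm-minimizing, incompressible and without sphere components. Since $P'$ is irreducible, we can isotope $\Sigma$ so that it meets the incompressible tori $\partial H'$ in curves that are essential in $\Sigma$. These curves cut off no disk, so $S=\Sigma\cap H'$ satisfies $\chi_-(S)\leq x(\sigma_\epsilon)$.

We conclude by the Gromov--Thurston straightening argument \cite{Gromov}. The relative fundamental class of $S$ is represented by real singular cycles with $\ell^1$ norm arbitrarily close to $2\chi_-(S)$. Straighten such a cycle in the complete hyperbolic manifold containing $H'$. Horoballs are convex, so the straightened chain represents the same class relative to the cusp neighborhoods, where $\Omega$ vanishes. A geodesic triangle has area at most $\pi$. Hence
\[
\Big|\int_\Sigma\Omega\Big|\leq2\pi C_0\,\chi_-(S)\leq 2\pi C_0\,x(\sigma_\epsilon).
\]
The lemma follows from \eqref{eq_dual} and \eqref{eq_pairing}.
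\end{proof}

\subsection{Counting Euler classes}

\begin{lemma}\label{lemma_signs}
At least half of the vectors $\epsilon\in\{\pm1\}^I$ satisfy $\|\epsilon\|>d/10$.
\end{lemma}

\begin{proof}
The minimum defining $\|\epsilon\|$ is attained at an integral cochain. Indeed, let $w$ be a real $0$-cochain and let $t$ be uniform in $[0,1]$. On each edge, $\delta\lfloor w+t\rfloor$ takes its values in two consecutive integers and has mean $\delta w$. As $\epsilon$ is integral, the mean of $|\epsilon-\delta\lfloor w+t\rfloor|_1$ is $|\epsilon-\delta w|_1$.

So if $\|\epsilon\|\leq d/10$, then $\epsilon$ is cohomologous to some $y\in\Z^I$ with $|y|_1\leq d/10$. The number of such $y$ is at most
\[
10^{d/10}\sum_{y\in\Z^I}10^{-|y|_1}=10^{d/10}\Big(\frac{11}{9}\Big)^{2d}<2^d .
\]
Two cohomologous cochains that agree on a spanning tree are equal, so each class contains at most $2^{d-1}$ sign vectors. Thus at most $2^{2d-1}$ of the $2^{2d}$ sign vectors satisfy $\|\epsilon\|\leq d/10$.
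\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_euler}]
View $H_1(B';\R)$ as the space of cycles in $\R^I$. Then $\psi'_*\PD(e(\eta))$ is the vector $(\langle e(\eta),\Sigma_j\rangle)_{j\in I}$. Let $\mathcal V$ be the set of these vectors, for $\eta$ weakly fillable and positive on $M'$. By Fact~\ref{fact_fill}, every $v\in\mathcal V$ satisfies
\[
|v|_\infty\leq C_2:=\max\big(1,\chi_-(\Sigma^1),\chi_-(\Sigma^2)\big).
\]

Let $\epsilon$ be a sign vector with $\|\epsilon\|>d/10$, and put $c_0=1/(10C_1)$. By Lemma~\ref{lemma_norm}, $x(\sigma_\epsilon)\geq c_0d$. Theorem~\ref{thm_gabai} gives a weakly fillable structure on $P'$ whose Euler class is at least $c_0d$ on $\sigma_\epsilon$. Take its connected sum with weakly fillable structures on the copies of $Y$. This does not change the values of the Euler class on the surfaces $\Sigma_j$. So there is $v\in\mathcal V$ with $\langle\epsilon,v\rangle\geq c_0d$.

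For a fixed $v\in\mathcal V$ and a uniformly random sign vector $\epsilon$, Hoeffding's inequality gives
\[
\operatorname{Prob}\big(\langle\epsilon,v\rangle\geq c_0d\big)\leq\exp\Big(-\frac{(c_0d)^2}{2\cdot2d\,C_2^2}\Big)=\exp(-cd),\qquad c=\frac{c_0^2}{4C_2^2}.
\]
By Lemma~\ref{lemma_signs}, the union of these events over $v\in\mathcal V$ has probability at least $\frac12$. Hence $\#\mathcal V\geq\frac12\exp(cd)$.
\end{proof}

\section{Exponential growth of periodic orbits}\label{sec_growth}

Let $M$ and $\alpha_0$ be as in Theorem~\ref{thm_main}. Let $M_0$, $\psi$ and $c$ be given by Theorem~\ref{thm_euler}, and let $K$ be given by Theorem~\ref{thm_covers} for the lift of $\alpha_0$ to $M_0$. Set $\kappa=c/K$.

Consider $\alpha=f\alpha_0$ with $0<f\leq1$ and lift it to $M_0$. For a non-trivial conjugacy class $w$ of $F_2$, let $T(w)\in(0,\infty]$ be the infimum of the periods of the periodic orbits in $M_0$, simple or not, whose image under $\psi$ represents $w$.

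\begin{proposition}\label{prop_series}
The series $\sum_w\exp(-sT(w))$ diverges for $0<s<\kappa$.
\end{proposition}

\begin{proof}
Assume that it converges for some $s>0$. Choose a decreasing sequence of finite index normal subgroups $G_k\subset F_2$ with trivial intersection, and let $d_k\to\infty$ be their indices. Let $\psi_k:M_k\to B_k$ be the corresponding pull-backs of $\psi$. Each $w$ is contained in only finitely many $G_k$, so
\[
\delta_k=\sum_{w\subset G_k}\exp(-sT(w))\longrightarrow0 .
\]

By Theorems~\ref{thm_covers} and~\ref{thm_euler}, at least $\frac12\exp(cd_k)$ classes in $H_1(B_k;\R)$ have the form $\sum\pm(\psi_k)_*[\gamma_i]$, where the $\gamma_i$ are periodic orbits in $M_k$ with total period at most $Kd_k$. We now bound the number of such classes from above.

Choose a based loop in $B$ in each class $w$. A \emph{label} consists of a class $w\subset G_k$, a vertex of $B_k$ and a sign. Its \emph{weight} is $T(w)$. A label determines an element of $H_1(B_k;\R)$: lift the chosen loop at the vertex and multiply by the sign.

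Orbits $\gamma_i$ whose image in $B_k$ is contractible can be discarded. Any other $\gamma_i$ projects to a periodic orbit in $M_0$, whose image in $B$ represents a non-trivial class $w\subset G_k$. The period of $\gamma_i$ is at least $T(w)$. Lifting a free homotopy shows that $\pm(\psi_k)_*[\gamma_i]$ is the element determined by one of the $2d_k$ labels with first entry $w$. So each of our classes is determined by a finite multiset of labels with total weight at most $Kd_k$.

When $\delta_k\leq\frac12$, the number of these multisets is at most
\[
\exp(sKd_k)\prod_{w\subset G_k}\big(1-\exp(-sT(w))\big)^{-2d_k}\leq\exp\big((sK+4\delta_k)d_k\big).
\]
Comparing the two bounds and letting $k\to\infty$, we obtain $c\leq sK$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Multiplying $\alpha$ by a constant multiplies all periods by that constant and divides the entropy by it. So we may assume $\max f=1$.

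Let $n(L)$ be the number of classes $w$ with $T(w)<L$. It is finite, since loops of bounded length in $M_0$ represent finitely many free homotopy classes. Proposition~\ref{prop_series} gives
\[
\limsup_{L\to\infty}\frac{\log n(L)}{L}\geq\kappa .
\]
Orbits representing distinct classes $w$ are not freely homotopic in $M_0$. If $d_0$ is the degree of $M_0\to M$, at most $d_0$ free homotopy classes of $M_0$ project to a given class of $M$. Moreover, an orbit in $M$ with period at most $L$ covers a simple orbit at most $L/T_{\min}$ times, where $T_{\min}>0$ is a lower bound for the periods. Hence
\[
n(L)\leq d_0\,\frac{L}{T_{\min}}\,\Nf_L(\alpha).
\]
This proves the third inequality.

The second inequality is due to Alves \cite{Alves1}, and we recall the argument. There is $\delta>0$ such that two periodic orbits are freely homotopic whenever their periods are at most $L$, differ by at most $\delta$, and the orbits stay $\delta$-close during the time interval $[0,L]$. Choose one orbit in each class counted by $\Nf_L(\alpha)$ and sort the periods into intervals of length $\delta$. This gives an $(L,\delta)$-separated set with at least $\Nf_L(\alpha)/(1+L/\delta)$ points, and the inequality follows.

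In particular, $\htop(\alpha)>0$. Lima and Sarig \cite{LS} proved that a smooth flow without fixed points on a closed $3$-manifold, with topological entropy $h>0$, has at least $C\exp(hL)/L$ simple periodic orbits of period at most $L$, for some $C>0$ and all large $L$. This gives the first inequality.
\end{proof}

\end{document}
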